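\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand\X{\mathfrak X}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbb E}
\newcommand\Prob{\mathbb P}
\newcommand\Ga{\Gamma}
\newcommand\ga{\gamma}
\newcommand\De{\Delta}
\newcommand\La{\Lambda}
\newcommand\la{\lambda}
\newcommand\epsi{\varepsilon}
\newcommand\Conf{\operatorname{Conf}}
\newcommand\tr{\operatorname{tr}}
\newcommand\supp{\operatorname{supp}}
\newcommand\pinv{p_{\mathrm{inv}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincorollary}{Corollary}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{claim}{Claim}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

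\begin{document}

\title[The Bernoulli domination property]
{The Bernoulli domination property for determinantal measures on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Ga$ be a countable group and let $K$ be an equivariant operator in
$\ell^2(\Ga)$ with $0\le K\le1$. The principal minors of $K$ define an
invariant determinantal measure $P_K$ on subsets of $\Ga$. A conjecture
recorded in Lyons' 2014 ICM address says that the best Bernoulli bounds for
$P_K$, in the stochastic order, are given by the Fuglede--Kadison determinants
of $K$ and $1-K$.

Theorem: The conjectured bounds hold on every group and are realized by
invariant monotone couplings. They are optimal for all $K$ if and only if
$\Ga$ is amenable.

We also find the optimal bounds in all cases. As an application, every
nonamenable group carries two stochastically ordered invariant measures, one of
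them Bernoulli, which have no invariant monotone coupling.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\subsection{Preliminaries: a general problem}
Let $\X$ be a countable set. Its subsets are called \emph{configurations}; they
form the compact space $\Conf(\X)=\{0,1\}^\X$. A \emph{monotone coupling} of
probability measures $P'$ and $P$ on this space is a joint law of two
configurations $X'\subseteq X$ with marginals $P'$ and $P$. When one exists, we
write $P'\preceq P$. By Strassen's theorem \cite{St}, this happens exactly when
$P'(\mathcal A)\le P(\mathcal A)$ for every increasing event $\mathcal A$. If a
group $G$ permutes $\X$ and the coupling can be chosen $G$-invariant, we write
$P'\preceq_GP$.

A function $p:\X\to[0,1]$ defines the \emph{Bernoulli measure} $B_p$, under
which the points $x$ are occupied independently with probabilities $p(x)$. More
generally, a \emph{positive contraction} $K$ in $\ell^2(\X)$, that is, a
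selfadjoint operator with $0\le K\le1$, defines the \emph{determinantal
measure} $P_K$ by
$$
P_K\{X\supseteq A\}=\det K_A, \qquad A\Subset\X,
$$
see \cite{Ly1}, \cite{So}. Here $A\Subset\X$ means that $A$ is a finite subset,
and $K_A$ is the matrix $[K(x,y)]_{x,y\in A}$.

\begin{problem}\label{P1}
For which $p$ does one have $B_p\preceq P_K$, or $P_K\preceq B_p$?
\end{problem}

The standard tool is the theorem that $K'\le K$ implies $P_{K'}\preceq P_K$
\cite{Ly1}, \cite{BBL}. For constant $p$ it gives $B_p\preceq P_K$ only up to
the bottom of the spectrum of $K$, which is usually far from the truth.

\begin{problem}\label{P2}
Let a countable group $\Ga$ act on itself by left shifts. For which $\Ga$ does
$P'\preceq P$ imply $P'\preceq_\Ga P$ for all invariant measures on
$\Conf(\Ga)$?
\end{problem}

For amenable groups the implication follows by averaging. Whether it always
holds was asked in \cite{AL}, and Mester \cite{Me} gave a counterexample on a
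specially constructed Cayley graph. In the positive direction, Bowen \cite{Bo}
found invariant monotone couplings of the wired and free spanning forests on
residually amenable groups. Lyons and Thom \cite{LT} found them on sofic
groups, for all determinantal measures with equivariant kernels $K'\le K$.

\subsection{Determinantal measures on groups}
Take $\X=\Ga$, with identity element $e$, and assume that $K$ is
\emph{equivariant}: $K(gx,gy)=K(x,y)$. Then $P_K$ is invariant. The
\emph{Fuglede--Kadison determinant} of $K$ is
$$
\De(K)=\exp\int\log\la\;m(d\la),
$$
where $m$ is the spectral measure of $K$ at the basis vector $\delta_e$. It
equals $0$ when the integral is $-\infty$.

For $\Ga=\Z^d$, the number $\De(K)$ is the geometric mean of the Fourier
transform of the kernel. In this case Lyons and Steif \cite[\S5]{LS} proved
that $B_p\preceq P_K$ if and only if $p\le\De(K)$. Their proof uses the
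lexicographic order and Szeg\H o's theorem. Lyons' ICM address
\cite[\S5]{Ly2} records the conjecture that no structure on the group is
needed; see also \cite{LT}.

\begin{conjecture}
For every countable group $\Ga$ and every equivariant positive contraction $K$
in $\ell^2(\Ga)$,
$$
B_{\De(K)}\preceq P_K\preceq B_{1-\De(1-K)},
$$
and these bounds are optimal.
\end{conjecture}

Two related facts are known. Li and Thom \cite{LiT} extended Szeg\H o's theorem
to all amenable groups. Another argument from \cite{LS} works on any group, but
it gives only the harmonic mean of the spectral measure in place of the
geometric mean. I know of no earlier proof of the conjectured bounds for a
general group.

\subsection{The main result}
For constant $p$, set
$$
p_*(K)=\max\{p: B_p\preceq P_K\}, \qquad
\pinv(K)=\max\{p: B_p\preceq_\Ga P_K\}.
$$
The maxima exist by Lemma \ref{1.1}. Let $\Ga_K$ be the subgroup generated by
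the elements $g$ with $K(e,g)\ne0$.

\begin{maintheorem}
Let $\Ga$ be a countable group and $K$ an equivariant positive contraction in
$\ell^2(\Ga)$.

{\rm(i)} The conjectured bounds hold, with invariant couplings:
$$
B_{\De(K)}\preceq_\Ga P_K\preceq_\Ga B_{1-\De(1-K)}.
$$

{\rm(ii)} The optimal lower bound is
$$
p_*(K)=\inf_{\varnothing\ne A\Subset\Ga}(\det K_A)^{1/|A|}.
$$
If $\Ga_K$ is amenable, then $p_*(K)=\De(K)$. If $\Ga_K$ is nonamenable and
$\De(K)>0$, then $p_*(K)>\De(K)$.

{\rm(iii)} If $\Ga_K$ is nonamenable, then $\pinv(1-\epsi K)<p_*(1-\epsi K)$
for all sufficiently small $\epsi>0$.
\end{maintheorem}

The optimal upper bound is $1-p_*(1-K)$. Thus the inequalities of the
conjecture are always true, while its optimality assertion is true precisely
for amenable groups. Part (i) is not a case of the theorems on ordered kernels,
since $\De(K)\le K$ holds as an operator inequality only when $\De(K)=0$ or $K$
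is scalar.

Part (iii) answers Problem \ref{P2}.

\begin{maincorollary}
A countable group $\Ga$ is amenable if and only if $P'\preceq P$ implies
$P'\preceq_\Ga P$ for all invariant measures on $\Conf(\Ga)$. On every
nonamenable group there is a counterexample in which $P'$ is Bernoulli and $P$
is determinantal and finitely dependent.
\end{maincorollary}

In particular, there are counterexamples on all regular trees of degree at
least $3$. By the recent preprint \cite{OA}, which we do not use, both measures
in these examples are factors of independent random variables.

Problem \ref{P1} is solved in Theorem \ref{4.1}, for every $K$ and every
function $p$. I do not know a formula for $\pinv(K)$ on nonamenable groups. It
agrees with $\De(K)$ to second order near $K=1$ (Proposition \ref{5.3}), but it
can be strictly larger (Example \ref{5.4}).

\subsection{Scheme of proof of Main Theorem}
Our use of Radon--Nikod\'ym derivatives in part (i) echoes Olshanski's work on the quasi-invariance of the Gamma
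kernel measure \cite{Ol}. He computes, for finite configurations, the
Radon--Nikod\'ym derivative of an elementary change of the configuration. He
then passes to the limit with the help of multiplicative functionals, whose
expectations are determinants. His stated purpose is to use the derivatives for
constructing a dynamics.

We consider a different elementary change, the removal of one
particle, and construct a dynamics in which particles only disappear. Our
derivative is bounded, so the delicate operator estimates of \cite{Ol} are not
needed. For invertible $K$, put $h_K(x)=1/K^{-1}(x,x)$.

\begin{claim}\label{C1}
The Radon--Nikod\'ym derivative for the removal of a particle at $x$ is an
increasing function of the configuration, bounded by $h_K(x)^{-1}-1$.
\end{claim}

This is essentially the harmonic mean bound of \cite{LS}. Now consider the
following operation: choose a Bernoulli set of points, and resample each chosen
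point $x$ independently, making it occupied with probability $h_K(x)$. The
operation preserves the class of determinantal measures. As described, it both
creates and destroys particles.

\begin{claim}\label{C2}
The same law can be obtained by removing particles only, and this can be done
invariantly.
\end{claim}

Resampling all points at once gives just the harmonic mean. The gain comes from
resampling a small fraction of the points and then recomputing $h_K$.

\begin{claim}\label{C3}
When the steps are small, the iterated operation carries $P_K$ to a measure
close to $B_{\De(K)}$.
\end{claim}

Here is an informal explanation, which is not used in the proof. On a group,
small steps follow the equation $\dot K=h_K-K$. Along this flow $K$ tends to a
scalar, and the determinant is conserved:
$$
\frac{d}{dt}\log\De(K)=(K^{-1}\dot K)(e,e)=h_K\,K^{-1}(e,e)-1=0.
$$

These three claims give part (i). Part (ii) rests on the next one, where only
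the monotonicity in Claim \ref{C1} is used.

\begin{claim}\label{C4}
To verify that $B_p\preceq P_K$, it suffices to compare the probabilities of
the events $\{X\supseteq A\}$, $A\Subset\X$.
\end{claim}

On a nonamenable group every finite set has a large boundary. This makes the
minors $\det K_A$ exponentially larger than $\De(K)^{|A|}$. A count of pairs of
holes shows that, near $K=1$, invariant couplings cannot profit from this
excess to leading order. This gives part (iii).

\subsection{Organization of the paper}
Section \ref{s1} collects notation and standard facts. Claim \ref{C1} is proved
in Section \ref{s2}, Claims \ref{C2} and \ref{C3} in Section \ref{s3}, and
Claim \ref{C4} in Section \ref{s4}. No group structure on $\X$ is needed in
these sections. Section \ref{s5} completes the proofs of Main Theorem and its
corollary. Section \ref{s6} derives an optimal Poisson bound for determinantal
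processes in $\R^d$.

\section{Determinantal measures and related objects}\label{s1}

\subsection{Multiplicative functionals}
For a function $f$ supported on $T\Subset\X$, let
$\Phi_f(X)=\prod_{x\in X}(1+f(x))$. We identify a function with the operator of
multiplication by it. Expanding the product gives
\begin{equation}\label{f1.1}
\E_{P_K}\Phi_f=\det(1+fK_T).
\end{equation}
The functionals $\Phi_f$ span the cylinder functions. Hence entrywise
convergence of kernels implies weak convergence of the measures.

Suppose $0<K_T<1$, and put $L=K_T(1-K_T)^{-1}$. Substituting $f=z-1$ in
\eqref{f1.1}, we get $\det(1+zL)/\det(1+L)$. Comparison of coefficients yields
\begin{equation}\label{f1.2}
P_K\{X\cap T=\xi\}=\frac{\det L_\xi}{\det(1+L)}, \qquad \xi\subseteq T.
\end{equation}

\subsection{The particle/hole involution}\label{1-2}
By \eqref{f1.1} with $f=-1$ on $T$, the map $X\mapsto\X\setminus X$ takes $P_K$
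to $P_{1-K}$. It takes $B_p$ to $B_{1-p}$ and reverses the relations $\preceq$
and $\preceq_G$. So every lower bound for determinantal measures gives an upper
bound.

\subsection{Geometric means and symmetries}
For a bounded operator $K\ge0$, let $m_x$ be its spectral measure at
$\delta_x$, and set
$$
\ga_K(x)=\exp\int\log\la\;m_x(d\la).
$$
By monotone convergence, $\ga_{K+\tau}(x)\to\ga_K(x)$ as $\tau\downarrow0$. For
an equivariant operator on a group, $\ga_K\equiv\De(K)$.

Call a permutation $g$ of $\X$ a \emph{symmetry} of $K$ if
$$
K(gx,gy)=\phi(x)K(x,y)\overline{\phi(y)}
$$
for some function $\phi$ of modulus $1$. A symmetry preserves the spectral
measures $m_x$, and it preserves $P_K$ when $K$ is a positive contraction. It
is also a symmetry of $1-K$, and of $D(K+c)D$ for any constant $c$ and any
bounded real $g$-invariant function $D$.

\subsection{Invariant couplings}
The following lemma is standard. It includes the case of trivial $G$.

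\begin{lemma}\label{1.1}
The relation $\preceq_G$ is transitive. If $P'_n\preceq_GP_n$, and $P'_n\to P'$
and $P_n\to P$ weakly, then $P'\preceq_GP$.
\end{lemma}

\begin{proof}
Given invariant monotone couplings for $P''\preceq_GP'$ and $P'\preceq_GP$,
sample $X'$ from $P'$. Then sample $X''$ and $X$, conditionally independently,
from the two couplings. The law of the triple is uniquely determined by the two
couplings, so it is invariant.

For the second assertion, note that invariant measures supported on the closed
set $\{X'\subseteq X\}$ form a weakly compact set.
\end{proof}

\section{Radon--Nikod\'ym derivatives}\label{s2}

Let $S\Subset\X$ and $x\notin S$. For $\xi\subseteq S$ such that the event
$\{X\cap S=\xi\}$ has positive probability, put
$$
\pi(x\mid S,\xi)=P_K\{x\in X\mid X\cap S=\xi\}.
$$
The next proposition is known, cf.\ \cite[\S5]{LS}. We include the short proof.

\begin{proposition}\label{2.1}
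{\rm(i)} The quantity $\pi(x\mid S,\xi)$ does not increase when $\xi$ is
enlarged.

{\rm(ii)} If $K$ has a bounded inverse, then, almost surely,
$$
P_K\{x\in X\mid X\setminus\{x\}\}\ge h_K(x)=\frac1{K^{-1}(x,x)}.
$$
\end{proposition}

\begin{proof}
For a positive definite matrix $M$, the Schur complement formula gives
\begin{equation}\label{f2.1}
\frac{\det M_{\xi\cup\{x\}}}{\det M_\xi}
=\min\{(Mu,u): u(x)=1,\ \supp u\subseteq\xi\cup\{x\}\}.
\end{equation}

(i) Put $T=S\cup\{x\}$, and assume first that $0<K_T<1$. By \eqref{f1.2}, the
Radon--Nikod\'ym derivative for the removal of $x$ is
$$
\mu(x,\xi)=\frac{P_K\{X\cap T=\xi\}}{P_K\{X\cap T=\xi\cup\{x\}\}}
=\frac{\det L_\xi}{\det L_{\xi\cup\{x\}}}.
$$
It increases with $\xi$ by \eqref{f2.1}, and
$\pi(x\mid S,\xi)=1/(1+\mu(x,\xi))$. For general $K$, apply this to
$(1-2\tau)K+\tau$ and let $\tau\downarrow0$.

(ii) Here $\det K_S>0$, so (i) gives
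$$
\pi(x\mid S,\xi)\ge\pi(x\mid S,S)=\det K_T/\det K_S.
$$
If $u(x)=1$, then $1=|(u,\delta_x)|^2\le(Ku,u)\,K^{-1}(x,x)$ by the
Cauchy--Schwarz inequality. By \eqref{f2.1}, the last ratio is therefore at
least $h_K(x)$. Now let $S$ increase to $\X\setminus\{x\}$ and use martingale
convergence.
\end{proof}

\section{Removal of particles and the limit transition}\label{s3}

Throughout this section, $G$ is an arbitrary group of symmetries of the
positive contraction $K$.

\subsection{One step}
The construction below combines two familiar devices. One is thinning by
conditional probabilities, as in \cite{LS} and \cite{LSS}. The other is the
random past of Kieffer \cite{Ki}.

\begin{proposition}\label{3.1}
Let $K$ have a bounded inverse, and let $s:\X\to[0,1]$ be $G$-invariant. Then
$$
K'=\sqrt{1-s}\;K\,\sqrt{1-s}+s\,h_K
$$
is a positive contraction, and $P_{K'}\preceq_GP_K$.
\end{proposition}

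\begin{proof}
Write $h=h_K$. Since $K^{-1}\ge1$, we have $0<h\le1$. Therefore
$0\le K'\le(1-s)+s=1$.

\emph{Step} 1. We define the coupling. Let $X$ have law $P_K$. Let
$t=(t_x)_{x\in\X}$ and $u=(u_x)_{x\in\X}$ be independent uniform variables in
$[0,1]$, independent of $X$. The set of chosen points is
$U=\{x:t_x<s(x)\}$. Define the \emph{past} of $x$ as
$$
\Pi_x=\{y\ne x:\ y\notin U\ \text{or}\ t_y<t_x\}.
$$
Let $\mathcal F_x$ be the sigma-algebra generated by $t$ and $X\cap\Pi_x$, and
put $\pi_x=\Prob\{x\in X\mid\mathcal F_x\}$. This sigma-algebra is contained in
the one generated by $t$ and $X\setminus\{x\}$. Hence $\pi_x\ge h(x)$ almost
surely, by Proposition \ref{2.1}(ii). Set
$$
X'=(X\setminus U)\cup\{x\in X\cap U:\ u_x\le h(x)/\pi_x\}.
$$
Clearly $X'\subseteq X$.

\emph{Step} 2. The coupling is invariant. Indeed, each $g\in G$ preserves the
law of $(X,t,u)$ and the functions $s$ and $h$, and it carries $\mathcal F_x$
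to $\mathcal F_{gx}$. Conditional expectations are unique almost surely, so the
map $(X,t,u)\mapsto X'$ commutes with $g$ almost surely.

\emph{Step} 3. We identify the law of $X'$. Fix $A\Subset\X$ and condition on
$t$. List the points of $A\cap U$ as $x_1,\dots,x_m$ in increasing order of the
labels $t_x$. Integrating over $u$ gives the product
$$
\Prob\{X'\supseteq A\mid t,X\}
=1_{\{A\setminus U\subseteq X\}}
\prod_{j=1}^m\frac{h(x_j)\,1_{\{x_j\in X\}}}{\pi_{x_j}}.
$$
For $j<m$, the set $\Pi_{x_m}$ contains $x_j$ and $\Pi_{x_j}$. It also contains
$A\setminus U$. So all factors but the last are $\mathcal F_{x_m}$-measurable,
while the last has conditional expectation $h(x_m)$. Removing the factors one
at a time, we obtain
$$
\Prob\{X'\supseteq A\mid t\}=\det K_{A\setminus U}\prod_{x\in A\cap U}h(x).
$$
Averaging over $t$ gives
$$
\Prob\{X'\supseteq A\}
=\sum_{C\subseteq A}\det K_C\prod_{x\in C}(1-s(x))
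\prod_{x\in A\setminus C}s(x)h(x).
$$
The right-hand side is the expansion of $\det K'_A$ with respect to the
diagonal summand $sh$. Thus $X'$ has law $P_{K'}$.
\end{proof}

\subsection{Iteration}
The next theorem contains part (i) of Main Theorem.

\begin{theorem}\label{3.2}
For any positive contraction $K$ in $\ell^2(\X)$ and any group $G$ of its
symmetries,
$$
B_{\ga_K}\preceq_GP_K\preceq_GB_{1-\ga_{1-K}}.
$$
\end{theorem}

\begin{proof}
By Subsection \ref{1-2}, it suffices to prove the lower bound. In Steps 1--3 we
assume that $K\ge\tau$ for some $\tau>0$.

\emph{Step} 1. For $c\ge0$, put $r(x,c)=(K+c)^{-1}(x,x)$. This function is
$G$-invariant in $x$, continuous in $c$, and lies in $(0,1/\tau]$. Fix
$\eta>0$ and define
$$
d_n(x)=\prod_{j=0}^{n-1}\frac1{1+\eta\,r(x,j\eta)}, \qquad
K^{(n)}=\sqrt{d_n}\,(K+n\eta)\sqrt{d_n}.
$$
Then $K^{(0)}=K$, and $G$ consists of symmetries of each $K^{(n)}$. Each
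$K^{(n)}$ has a bounded inverse, because $d_n\ge(1+\eta/\tau)^{-n}$.

Abbreviate $r=r(\,\cdot\,,n\eta)$. Then $h_{K^{(n)}}=d_n/r$. For
$s=\eta r/(1+\eta r)$ we have
$$
(1-s)\,d_n=d_{n+1}, \qquad s\,h_{K^{(n)}}=\eta\,d_{n+1}.
$$
So the operation of Proposition \ref{3.1} takes $K^{(n)}$ to $K^{(n+1)}$. By
induction and Lemma \ref{1.1}, every $K^{(n)}$ is a positive contraction and
$P_{K^{(n)}}\preceq_GP_K$.

\emph{Step} 2. Fix $c>0$, take $\eta=c/n$, and let $n\to\infty$. By convergence
of Riemann sums and the spectral theorem,
$$
\log d_n(x)\longrightarrow-\int_0^c r(x,v)\,dv
=\log\ga_K(x)-\log\ga_{K+c}(x).
$$
Hence the kernels converge entrywise to the positive contraction
$$
K^{[c]}=\sqrt{\frac{\ga_K}{\ga_{K+c}}}\;(K+c)\,
\sqrt{\frac{\ga_K}{\ga_{K+c}}}.
$$
By Lemma \ref{1.1}, $P_{K^{[c]}}\preceq_GP_K$.

\emph{Step} 3. We have $c\le\ga_{K+c}\le c+1$. Therefore, as $c\to\infty$, the
kernel $K^{[c]}$ converges entrywise to the diagonal kernel $\ga_K$, whose
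determinantal measure is $B_{\ga_K}$. Lemma \ref{1.1} gives
$B_{\ga_K}\preceq_GP_K$.

\emph{Step} 4. For general $K$, apply the result to $(K+\tau)/(1+\tau)$. As
$\tau\downarrow0$, these operators converge to $K$ and their geometric means
converge pointwise to $\ga_K$. One more application of Lemma \ref{1.1}
completes the proof.
\end{proof}

\section{A criterion for domination}\label{s4}

For $A\Subset\X$, write $p^A=\prod_{x\in A}p(x)$.

\begin{theorem}\label{4.1}
Let $K$ be a positive contraction in $\ell^2(\X)$, and let $p:\X\to[0,1]$. Then
$$
B_p\preceq P_K\quad\Longleftrightarrow\quad
p^A\le\det K_A\ \text{ for all }A\Subset\X.
$$
Likewise, $P_K\preceq B_p$ if and only if $(1-p)^A\le\det(1-K_A)$ for all
$A\Subset\X$.
\end{theorem}

\noindent\emph{Comments.} Criteria of this shape were known for stationary
measures on $\Z^d$, both determinantal \cite{LS} and positively dependent
\cite{LiS}. The analogous statement for a sum of independent indicators is in
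\cite{BSC}. The device of varying two parameters at a time, used in Step 2, is
familiar from Hoeffding \cite{Ho} and from pipage rounding \cite{AS}.

\begin{proof}
The second assertion follows from the first by Subsection \ref{1-2}. Necessity
is clear, since the events $\{X\supseteq A\}$ are increasing.

For sufficiency, Lemma \ref{1.1} allows us to replace $p$ by its restriction to
a finite set on which it is positive. So assume that $\X$ is finite and $p>0$.

We prove the statement for every probability measure $P$ on $\Conf(\X)$ which
has the monotonicity property of Proposition \ref{2.1}(i), for all $S$ and $x$.
This property passes to marginals, and to conditional measures given the
configuration on a subset. Put $\rho(A)=P\{X\supseteq A\}$. The hypothesis is
\begin{equation}\label{f4.1}
0<p^A\le\rho(A), \qquad A\subseteq\X.
\end{equation}
We use induction on $|\X|$. The case $|\X|\le1$ is trivial.

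\emph{Step} 1. Suppose that $p^S=\rho(S)$ for some nonempty proper subset
$S\subset\X$. By induction, the restriction of $P$ to $S$ dominates that of
$B_p$.

Let $\xi\subseteq S$ have positive probability, and let
$A=\{x_1,\dots,x_m\}$ be disjoint from $S$. Put
$S_j=S\cup\{x_1,\dots,x_j\}$. Condition successively on $x_1,x_2,\dots$ being
occupied. The monotonicity property gives
$$
P\{X\supseteq A\mid X\cap S=\xi\}
\ge\prod_{j=1}^m\frac{\rho(S_j)}{\rho(S_{j-1})}
=\frac{\rho(S\cup A)}{\rho(S)}\ge\frac{p^{S\cup A}}{p^S}=p^A.
$$
By induction, each conditional measure on $\X\setminus S$ dominates the same
measure, namely the restriction of $B_p$. Couple first on $S$, and then
conditionally on $\X\setminus S$. The two parts of the smaller configuration
are independent, so $B_p\preceq P$.

\emph{Step} 2. In the general case, choose two points $x\ne y$. For $\theta>0$,
let $p_\theta$ be obtained from $p$ by replacing $p(x)$ with $\theta p(x)$ and
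$p(y)$ with $p(y)/\theta$. Then $p_\theta$ satisfies \eqref{f4.1} exactly for
$\theta\in[\theta_-,\theta_+]$, where
$$
\theta_+=\min_{A\ni x,\ A\not\ni y}\frac{\rho(A)}{p^A}\ge1, \qquad
\theta_-=\max_{A\ni y,\ A\not\ni x}\frac{p^A}{\rho(A)}\in(0,1].
$$
In particular, $p_\theta\le1$ on this interval. At either endpoint, equality
holds in \eqref{f4.1} for a set containing exactly one of $x$ and $y$. So
$B_{p_{\theta_\pm}}\preceq P$ by Step 1.

Let $\mathcal A$ be an increasing event. As a function of $p(x)$ and $p(y)$,
$$
B_p(\mathcal A)=a_0+a_1p(x)+a_2p(y)+a_3p(x)p(y).
$$
Here $a_1\ge0$, since $a_1$ is the increase in probability when
$(p(x),p(y))$ changes from $(0,0)$ to $(1,0)$. Similarly $a_2\ge0$. The product
$p_\theta(x)p_\theta(y)$ does not depend on $\theta$. Hence
$\theta\mapsto B_{p_\theta}(\mathcal A)$ is convex, and
$$
B_p(\mathcal A)\le\max_\pm B_{p_{\theta_\pm}}(\mathcal A)\le P(\mathcal A).
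$$
By Strassen's theorem, $B_p\preceq P$.
\end{proof}

\section{Main result: End of proof}\label{s5}

\subsection{Minors and boundaries}
For a bounded selfadjoint operator $T$ and $A\Subset\X$, set
$$
\sigma_T(A)=\sum_{x\in A,\ y\notin A}|T(x,y)|^2.
$$
The next lemma is a form of a standard proof of Szeg\H o's theorem, cf.\
\cite{LaS}.

\begin{lemma}\label{5.1}
If $0<a\le T\le b$, then
$$
\frac{\sigma_T(A)}{2b^2}\le\log\det T_A-\sum_{x\in A}\log\ga_T(x)
\le\frac{\sigma_T(A)}{2a^2}.
$$
\end{lemma}

\begin{proof}
For $\la,\mu\in[a,b]$, Taylor's formula gives
$$
\frac{(\la-\mu)^2}{2b^2}\le\log\mu-\log\la+\frac{\la-\mu}{\mu}
\le\frac{(\la-\mu)^2}{2a^2}.
$$
Let $v_i$ be an orthonormal eigenbasis of $T_A$, with eigenvalues $\mu_i$. The
spectral measure of $T$ at $v_i$ has mean $\mu_i$ and variance
$$
\Vert(T-\mu_i)v_i\Vert^2=\Vert1_{\X\setminus A}Tv_i\Vert^2.
$$
Integrate the inequalities against this measure, with $\mu=\mu_i$, and sum over
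$i$. The variances add up to $\sigma_T(A)$, and the numbers
$((\log T)v_i,v_i)$ add up to $\sum_{x\in A}\log\ga_T(x)$.
\end{proof}

From now on $\X=\Ga$ and $K$ is equivariant. Then
\begin{equation}\label{f5.1}
\sigma_K(A)=\sum_{g\in\Ga}|K(e,g)|^2\,|Ag\setminus A|.
\end{equation}
Let $\iota(K)$ be the infimum of $\sigma_K(A)/|A|$ over nonempty $A\Subset\Ga$.

Theorem \ref{4.1} gives the formula for $p_*(K)$ in part (ii) of Main Theorem.
The rest of part (ii) is contained in the next proposition. Its assertion about
the amenable case uses the determinant identity of \cite{LiT}, which we
rederive.

\begin{proposition}\label{5.2}
One always has $p_*(K)\ge\De(K)\,e^{\iota(K)/2}$. If $\Ga_K$ is nonamenable,
then $\iota(K)>0$. If $\Ga_K$ is amenable, then $p_*(K)=\De(K)$.
\end{proposition}

\begin{proof}
Apply the lower bound of Lemma \ref{5.1} to $T=K+\tau$ and let
$\tau\downarrow0$. We get
$$
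\det K_A\ge\De(K)^{|A|}\,e^{\sigma_K(A)/2}.
$$
By Theorem \ref{4.1}, this proves the first assertion.

Suppose $\Ga_K$ is nonamenable. An increasing union of amenable groups is
amenable, so some finite set $S$ of elements with $K(e,g)\ne0$ generates a
nonamenable subgroup $H$. By F\o lner's criterion there is $c>0$ such that
$$
\sum_{g\in S}|Ag\setminus A|\ge c|A|, \qquad A\Subset H.
$$
Splitting a set into its intersections with the left cosets of $H$ extends this
to all $A\Subset\Ga$. Now \eqref{f5.1} shows that $\iota(K)>0$.

Suppose $\Ga_K$ is amenable. Take nonempty sets $A_n\Subset\Ga_K$ with
$|A_ng\setminus A_n|/|A_n|\to0$ for every $g\in\Ga_K$. By \eqref{f5.1} and
dominated convergence, $\sigma_K(A_n)/|A_n|\to0$. Lemma \ref{5.1} gives, for
every $\tau>0$,
$$
p_*(K)\le\lim_{n\to\infty}\bigl(\det(K_{A_n}+\tau)\bigr)^{1/|A_n|}
=\De(K+\tau).
$$
Let $\tau\downarrow0$.
\end{proof}

\subsection{An obstruction to invariant couplings}

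\begin{proposition}\label{5.3}
For any equivariant positive contraction $K$,
$$
\pinv(1-\epsi K)=\De(1-\epsi K)+o(\epsi^2), \qquad \epsi\downarrow0.
$$
\end{proposition}

\begin{proof}
Put $\kappa=K(e,e)$ and $v=\sum_{g\ne e}|K(e,g)|^2$. Since
$K^2(e,e)=\kappa^2+v$, expanding the logarithm and then the exponential gives
\begin{equation}\label{f5.2}
\De(1-\epsi K)=1-\epsi\kappa-\tfrac12\epsi^2v+O(\epsi^3).
\end{equation}
Let $q=1-\pinv(1-\epsi K)$. By Theorem \ref{3.2}, $q\le1-\De(1-\epsi K)$. In
particular $q=O(\epsi)$, and it remains to bound $q$ from below.

The particle/hole involution provides an invariant coupling $Z\subseteq W$, in
which $Z$ has law $P_{\epsi K}$ and $W$ has law $B_q$. Thus
$$
\Prob\{e\in W\setminus Z\}=q-\epsi\kappa\ge0.
$$
For $g\ne e$ we have
$$
\Prob\{e,g\in W\}-\Prob\{e,g\in Z\}
=q^2-\epsi^2\kappa^2+\epsi^2|K(e,g)|^2\ge\epsi^2|K(e,g)|^2.
$$
If both points lie in $W$ but not both lie in $Z$, then one of them lies in
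$W\setminus Z$. So the left-hand side is at most
$$
\Prob\{e\in W\setminus Z,\ g\in W\}+\Prob\{g\in W\setminus Z,\ e\in W\}.
$$
By invariance of the coupling, the second term equals
$\Prob\{e\in W\setminus Z,\ g^{-1}\in W\}$. This instance of the mass transport
principle is the only place where we use that the coupling is invariant.

Sum over $g$ in a finite set $S=S^{-1}$ not containing $e$, and put
$N=|W\cap S|$. Since $N\le1+\binom N2$ and $W$ is Bernoulli,
\begin{align*}
\epsi^2\sum_{g\in S}|K(e,g)|^2
&\le2\,\E\bigl(1_{\{e\in W\setminus Z\}}N\bigr)\\
&\le2\,\Prob\{e\in W\setminus Z\}
+2\,\E\Bigl(1_{\{e\in W\}}\tbinom N2\Bigr)\\
&\le2(q-\epsi\kappa)+|S|^2q^3.
\end{align*}
Divide by $\epsi^2$, let $\epsi\downarrow0$, and then let $S$ exhaust
$\Ga\setminus\{e\}$. We obtain
$q\ge\epsi\kappa+\frac12\epsi^2v+o(\epsi^2)$. Together with \eqref{f5.2}, this
proves the proposition.
\end{proof}

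\begin{proof}[Proof of part {\rm(iii)} of Main Theorem]
We have $\iota(1-\epsi K)=\epsi^2\iota(K)$, and $\De(1-\epsi K)\to1$ as
$\epsi\downarrow0$. Hence Propositions \ref{5.2} and \ref{5.3} give
$$
p_*(1-\epsi K)-\pinv(1-\epsi K)\ge\tfrac12\,\iota(K)\,\epsi^2+o(\epsi^2).
$$
If $\Ga_K$ is nonamenable, then $\iota(K)>0$.
\end{proof}

\begin{proof}[Derivation of the corollary]
If $\Ga$ is amenable, it has a fixed point in the nonempty compact convex set
of monotone couplings of $P'$ and $P$.

If $\Ga$ is nonamenable, choose a finite set $S=S^{-1}$ generating a
nonamenable subgroup, and define
$$
(Ku)(x)=\frac12\Bigl(u(x)+\frac1{|S|}\sum_{g\in S}u(xg)\Bigr).
$$
This is an equivariant positive contraction, and $\Ga_K$ is generated by $S$.
For small $\epsi$, take $P=P_{1-\epsi K}$ and $P'=B_p$ with
$p=p_*(1-\epsi K)$. Then $P'\preceq P$, but by part (iii) there is no invariant
monotone coupling. The kernel has finite range, so $P$ is finitely dependent.
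\end{proof}

The same operator $1-\epsi K$ has positive Fuglede--Kadison determinant. By
part (ii), it is a counterexample to the optimality assertion of the conjecture
on the given nonamenable group.

One might try to rescue that assertion by allowing only invariant couplings.
Despite Proposition \ref{5.3}, this fails too.

\begin{example}\label{5.4}
Let $\Ga=\Z/3\Z*\Z/3\Z$. Its elements are the edges of the $3$-regular tree
whose vertices are the left cosets of the two factors. For a vertex $w$, put
$(Ju)(w)=\sum_{x\ni w}u(x)$. Then $K=\frac16J^*J$ is an equivariant positive
contraction. We show that
$$
\De(K)=0, \qquad \pinv(K)\ge\tfrac1{12}.
$$

Let $u(x)=(-\frac12)^n$ for the edges $x$ at distance $n$ from the edge $e$.
This function is square summable, $Ju=0$, and $u(e)\ne0$. So the spectral
measure of $K$ has an atom at $0$, and $\De(K)=0$.

Looking at a leaf of the support shows that $J$ annihilates no nonzero finitely
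supported function. Hence $\det(J^*J)_A$ is a positive integer, and
$\det K_A\ge6^{-|A|}$. By Theorem \ref{4.1}, $B_{1/6}\preceq P_{K_C}$ for every
$C\Subset\Ga$. Choose such couplings equivariantly in $C$. To do so, pick one
set in each orbit and average its coupling over its finite stabilizer.

Now let $X$ have law $P_K$, and let $U$ be an independent configuration with
law $B_{1/2}$. This is critical percolation on the tree, so all clusters of $U$
are finite. The matrix $K_U$ is block diagonal with respect to the clusters.
Given $U$, the restrictions of $X$ to different clusters are therefore
independent. In each cluster $C$, independently, sample a subset of $X\cap C$
from the chosen coupling, conditionally on $X\cap C$. The union of these
subsets has law $B_{1/12}$, and it is invariantly coupled with $X$.
\end{example}

\section{Domination by Poisson processes}\label{s6}

Let $K\ge0$ be a locally trace class operator in $L^2(\R^d)$ with
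$\Vert K\Vert<1$. It defines a determinantal point process $X$, for which
\eqref{f1.1} holds with a Fredholm determinant \cite{So}. Georgii and Yoo
\cite{GY} proved that $X$ is dominated by a Poisson process whose intensity is
the diagonal of $K(1-K)^{-1}$. Theorem \ref{3.2} replaces this operator by the
smaller operator $M=-\log(1-K)$. The latter is locally trace class, being
bounded above by a multiple of $K$.

\begin{theorem}\label{6.1}
The process $X$ can be realized as a subset of a Poisson process with intensity
measure $\nu(\La)=\tr(1_\La M1_\La)$.

If $K$ is the Fourier multiplier by a function $\varphi\in L^1(\R^d)$, then $X$
is dominated by the homogeneous Poisson process of intensity $z$ if and only if
$$
z\ge z_0:=-\int_{\R^d}\log(1-\varphi(\omega))\,d\omega.
$$
Here the Fourier transform is normalized so that
$K(x,x)=\int\varphi(\omega)\,d\omega$.
\end{theorem}

\begin{proof}
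We use Goldman's discretization \cite{Go}. Divide $\R^d$ into cubes $C_i$ of
diameter $\epsi$. Choose an orthonormal basis $\X_i$ in each $L^2(C_i)$, and
let $\X$ be their union. View $K$ as an operator in $\ell^2(\X)$, and let $Z$
have the corresponding discrete determinantal law.

The families $(|X\cap C_i|)$ and $(|Z\cap\X_i|)$ have the same law. Indeed, by
\eqref{f1.1}, extended to trace class operators by approximation, their
generating functions are the same Fredholm determinants.

By Theorem \ref{3.2}, $Z$ is dominated by independent indicators with means
$1-\exp(-(Mb,b))$, where $b\in\X$. Each indicator is dominated by a Poisson
variable with mean $(Mb,b)$. The sum of these means over $\X_i$ is $\nu(C_i)$.
Hence $X$ can be coupled with a Poisson process $W$ of intensity $\nu$ so that
$|X\cap C_i|\le|W\cap C_i|$ for all $i$.

The marginals do not depend on $\epsi$, so these couplings have a weak limit
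point as $\epsi\downarrow0$. For a continuous compactly supported $f\ge0$, put
$f_r(x)=\sup_{|y-x|\le r}f(y)$. The inequality
$$
\sum_{x\in X}f(x)\le\sum_{x\in W}f_r(x)
$$
holds whenever $\epsi\le r$, and it defines a closed set of pairs. So it holds
in the limit, for every $r>0$. Letting $r\downarrow0$, with $f$ running over a
countable dense family, gives $X\subseteq W$.

For a Fourier multiplier, $\nu$ is $z_0$ times Lebesgue measure. This proves
sufficiency. Conversely, domination implies, for the probability that a cube
$\La$ is empty, that $\det(1-K_\La)\ge e^{-z|\La|}$. Apply the proof of Lemma
\ref{5.1} to $T=1-K$, with an orthonormal eigenbasis of $K_\La$ in $L^2(\La)$.
It gives
$$
\log\det(1-K_\La)+z_0|\La|
\le\frac1{2(1-\Vert K\Vert)^2}
\int_\La\int_{\R^d\setminus\La}|K(x,y)|^2\,dy\,dx.
$$
The right-hand side is $o(|\La|)$ as the cube grows, because
$K(0,\,\cdot\,)\in L^2(\R^d)$. Hence $z\ge z_0$.
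\end{proof}

\end{document}
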